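\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\T}{\mathbf T}
\newcommand{\ba}{\mathbf a}
\newcommand{\X}{\mathcal X}
\newcommand{\Z}{\mathcal Z}
\newcommand{\fr}{\mathfrak r}

\begin{document}
\title[Sharp threshold for 2D relativistic Euler]{The Sharp Low Regularity Threshold for the Two-Dimensional Relativistic Euler Equations with Rough Vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-dimensional relativistic Euler equations with logarithmic enthalpy and rescaled velocity in $H^s$, and vorticity in $H^\sigma$, where $\frac32<s<2$ and $s-1\le\sigma\le s$. Set
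$s_*(\sigma)=\max\{\frac74,\frac32+\frac{2}{5+2\sigma}\}$.

First, we prove local well-posedness whenever $\sigma>1$ and $s>s_*(\sigma)$. This removes the hypothesis $\nabla \mathbf w_0\in L^8$ from Zhang's theorem in $H^{\frac74+}\times H^{\frac32}$, and it allows every $\sigma>1$ once $s\ge\frac{25}{14}$.

Secondly, we prove norm inflation when $\sigma\le1$, and also, for $p=\varrho^A$ with $A>1$, when $s<s_*(\sigma)$. In particular, well-posedness in $H^{\frac74+}\times H^{1+}$, which holds for the stiff fluid, fails for polytropic fluids. The curve $s=s_*(\sigma)$ itself is left open.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Let $m=\mathrm{diag}(-1,1,1)$ be the Minkowski metric on $\R^{1+2}$, which we use to raise and lower indices. Greek indices run over $0,1,2$ and Latin indices over $1,2$. A perfect fluid with energy density $\varrho$, pressure $p(\varrho)$ and unit future timelike velocity $u$ obeys
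\begin{equation}\label{EQ}
\p_\alpha\mathcal Q^{\alpha\beta}=0,\qquad \mathcal Q^{\alpha\beta}=(p+\varrho)u^\alpha u^\beta+p\,m^{\alpha\beta}.
\end{equation}
We work on an open interval of densities on which $p$ is smooth, $p+\varrho>0$, and the sound speed $c_s=\sqrt{p'}$ lies in $(0,1]$. The main example is $p=\varrho^A$, called polytropic if $A>1$ and stiff if $A=1$.

\subsection{Historical results}
The energy method solves \eqref{EQ} in $H^s(\R^2)$ for $s>2$ \cite{M,LU}. For quasilinear wave equations, and hence for irrotational flows, this was lowered by Bahouri--Chemin \cite{BC}, Tataru \cite{T} and, in three dimensions, Klainerman--Rodnianski \cite{KR}. Smith and Tataru \cite{ST} reached $s>\frac74$ in two dimensions and $s>2$ in three. These exponents are optimal; see Lindblad \cite{L} and An--Chen--Yin \cite{ACY}.

With vorticity the equations become a wave-transport system \cite{DS}. Rough three-dimensional flows were constructed by Disconzi--Luo--Mazzone--Speck \cite{DLMS}, Wang \cite{W}, Andersson--Zhang \cite{AZ} and Zhang \cite{Z3}. The work closest to ours is that of Zhang \cite{Z}; see \cite{ZN} for the Newtonian case. For \eqref{EQ}, it gives existence and uniqueness when the enthalpy and velocity are in $H^{\frac74+}$, the vorticity $\mathbf w_0$ is in $H^{\frac32}$, and $\nabla\mathbf w_0\in L^8$. For the stiff fluid it requires only $\mathbf w_0\in H^{1+}$.

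On the negative side, Smith--Sogge \cite{SS} and Smith--Tataru \cite{ST0} showed that rough metrics can act as waveguides and destroy the linear Strichartz estimates. Avadanei \cite{Av} found losses for Euler flows near a vacuum boundary. The incompressible Euler equations are ill-posed for vorticity in $H^\sigma$ with $0<\sigma\le1$ \cite{BL,CMO}.

\subsection{Motivation}
It is natural to ask whether the exponents $H^{\frac74+}\times H^{1+}$ of the stiff fluid are valid for every equation of state. The following heuristic suggests that they are not.

A sound pulse of amplitude $\lambda^{-1}$, length $\lambda^{-1}$ and width $\mu$ steepens in unit time, and has $H^s$ norm $\lambda^{s-\frac32}\mu^{\frac12}$. Diffraction destroys it if $\mu\ll\lambda^{-\frac12}$, which explains the exponent $\frac74$. However, a shear of size $(\lambda\mu)^{-2}$ can hold a narrower pulse together, and its vorticity has $H^\sigma$ norm $\lambda^{-2}\mu^{-\frac52-\sigma}$. Both norms can be made small exactly when $s<\frac32+\frac2{5+2\sigma}$.

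We prove that this is the true threshold. There are three main ingredients.
\begin{itemize}
\item We follow the wave packet scheme of \cite{Sm,ST}, but build the packets on solutions of a \emph{viscous} eikonal equation. Parabolic smoothing replaces the characteristic energy estimates of \cite{ST,Z}, and only the sizes of $\p g$ and $\Box_gg$ matter.
\item We refine the frequency-dependent time intervals of \cite{BC,T} to space-time cubes adapted to the local size of the vorticity. Sound crosses a vortex quickly, so a Morawetz estimate controls the small cubes.
\item In the waveguides of \cite{SS,ST0}, a pulse changes phase at each focus, and its steepening averages out. We modulate the waveguide to defeat this cancellation, in the spirit of quasi-phase matching in optics.
\end{itemize}

\subsection{The good variables}
We use the variables of \cite{DS,DIT,Z}. Define the number density $q$ by $dq/q=d\varrho/(p+\varrho)$, and put
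\[
h=\log\frac{p+\varrho}{q},\qquad v=e^hu,\qquad J=qu .
\]
Then $dp=(p+\varrho)\,dh$, and $h$ ranges over an open interval $\mathcal I$. At infinity the fluid is at rest, and we normalize $q$ so that $h=0$ there. For any field $v$,
\begin{equation}\label{res}
\p_\alpha\mathcal Q^{\alpha\beta}=v^\beta\p_\alpha J^\alpha+J^\alpha(\p_\alpha v^\beta-\p^\beta v_\alpha).
\end{equation}
Thus \eqref{EQ} is equivalent to
\begin{equation}\label{E}
\p_\alpha J^\alpha=0,\qquad v^\alpha(\p_\alpha v_\beta-\p_\beta v_\alpha)=0 .
\end{equation}
The unknown is $U=(h,v^1,v^2)$, with $v^0=(e^{2h}+v^iv_i)^{1/2}$. Set
\[
\omega=\p_1v_2-\p_2v_1,\qquad \varpi=\omega/J^0,\qquad b^i=v^i/v^0,\qquad \T=\p_t+b\cdot\nabla,
\]
and
\[
\|U\|_{\X^{s,\sigma}}=\|U\|_{H^s}+\|\omega\|_{H^\sigma}.
\]
The vorticity $w^\alpha=\epsilon^{\alpha\beta\gamma}\p_\beta v_\gamma$ of \cite{Z} equals $\pm\varpi J^\alpha$. So for $\sigma\le s$, the functions $\mathbf w$, $\omega$, $\varpi$ belong to $H^\sigma$ simultaneously. The inverse acoustic metric is
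\[
g=\frac{G}{-G^{00}},\qquad G^{\alpha\beta}=\frac{\p J^\alpha}{\p v_\beta}=qe^{-h}\big(m^{\alpha\beta}-(c_s^{-2}-1)u^\alpha u^\beta\big),
\]
and $\Box_g=g^{\alpha\beta}\p_\alpha\p_\beta$. Note that $g^{00}=-1$, and that $g$ is positive definite on covectors annihilating $\T$.

\subsection{Wave-transport reduction}
\begin{lemma}\label{WT}
Let $U$ be a smooth solution with values in a compact set of states. With $\Phi$ denoting smooth functions of $v$, and for any smooth $F$,
\begin{gather}
\T\varpi=0,\qquad \Box_gh=\Phi\cdot(\p v,\p v),\qquad |\Box_gF(v)|\lesssim|\p v|^2+|\nabla\varpi|,\label{wt}\\
\p_1v_2-\p_2v_1=J^0\varpi,\qquad(\delta^{ij}-b^ib^j)\p_iv_j=\Phi\cdot\p h.\label{dc}
\end{gather}
\end{lemma}

\subsection{Notations}
We write $\nabla$ for the spatial gradient, $\p=(\p_t,\nabla)$, and $L^aL^b=L^a_tL^b_x$. The $P_\lambda$, $\lambda=1,2,4,\dots$, are the inhomogeneous Littlewood--Paley projections in space, and $f_\lambda=P_\lambda f$. A smooth solution is one in $C_tH^k$ for all $k$. In Sections \ref{S3}--\ref{S5} we put $B(t)=1+\|\p U(t)\|_{L^\infty}$. We often use the bound
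\begin{equation}\label{com}
\|[g,P]\nabla f\|_{L^2}\lesssim\|\nabla g\|_{L^\infty}\|f\|_{L^2}
\end{equation}
for smooth dyadic multipliers $P$, and the energy estimate for $\Box_g$ when $\p g\in L^1L^\infty$.

\section{Main results}

\subsection{Statement of results}
Recall that $s_*(\sigma)=\max\{\frac74,\frac32+\frac2{5+2\sigma}\}$.

\begin{theorem}\label{thm1}
Let $1<\sigma\le s<2$ and $s>s_*(\sigma)$. Given $M_0>0$ and a compact $\mathcal I_0\subset\mathcal I$, there are $T,\delta,M_1>0$ with the following property. If $\|U_0\|_{\X^{s,\sigma}}\le M_0$ and $h_0$ takes values in $\mathcal I_0$, then \eqref{E} has a solution $U\in C([-T,T];\X^{s,\sigma})$ with data $U_0$. It is unique in $C([-T,T];H^s)$, and the map $U_0\mapsto U$ is continuous from $\X^{s,\sigma}$ to $C([-T,T];\X^{s,\sigma})$. Moreover:
\begin{enumerate}
\item $\|U\|_{L^\infty\X^{s,\sigma}}+\|\p U\|_{L^4C^\delta}\le M_1$.
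\item If $1\le r\le s+1$, $k<r-(s_*(\sigma)-1)$ and $|t_0|\le T$, then the finite energy solutions of $\Box_gf=F$ satisfy
\begin{equation}\label{lin}
\|\p f\|_{L^\infty H^{r-1}}+\|\langle\nabla\rangle^{k-1}\p f\|_{L^4L^\infty}\lesssim\|\p f(t_0)\|_{H^{r-1}}+\|F\|_{L^1H^{r-1}} .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
For $\sigma=\frac32$ this gives the result of \cite[Theorem 2.2]{Z} without the hypothesis $\nabla\mathbf w_0\in L^8$, with continuous dependence, and with the full range $k<r-\frac34$. If $s\ge\frac{25}{14}$, every $\sigma\in(1,s]$ is allowed.
\end{remark}

For the converse, let $c=c_s|_{h=0}$ and
\[
\kappa_1=\frac{2(1-c^2)}c,\qquad \kappa_2=\kappa_1+2\frac{dc_s}{dh}\Big|_{h=0}.
\]
Both numbers are positive for polytropic fluids, and both vanish for the stiff fluid.

\begin{theorem}\label{thm2}
Let $\frac32<s<2$ and $s-1\le\sigma\le s$. Assume that either
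\begin{enumerate}
\item[(a)] $\sigma>1$, $s<s_*(\sigma)$ and $\kappa_1\kappa_2\ne0$, or
\item[(b)] $\sigma\le1$.
\end{enumerate}
Then for every $\epsilon>0$ there are data $U_0\in H^\infty$ with $\|U_0\|_{\X^{s,\sigma}}\le\epsilon$ for which \eqref{E} has no solution $U\in C([0,\epsilon];H^s)$ with $\sup_{t\le\epsilon}\|U(t)\|_{\X^{s,\sigma}}\le\epsilon^{-1}$.
\end{theorem}

\begin{remark}
For polytropic fluids, the two theorems decide every pair $(s,\sigma)$ in this range except those with $\sigma>1$ and $s=s_*(\sigma)$, which we do not treat. In particular, $\frac32$ is the least vorticity exponent that works for all $s>\frac74$. Case (b) shows that the condition $\sigma>1$ in the stiff result \cite[Theorem 2.3]{Z} is necessary.
\end{remark}

\subsection{Organization of the paper}
Section \ref{S3} contains the structure and energy estimates. Section \ref{S4} proves Theorem \ref{thm1} assuming Proposition \ref{P1}. Section \ref{S5} reduces that proposition to Proposition \ref{P2}, which is proved in Section \ref{S6}. Section \ref{S7} proves Theorem \ref{thm2}.

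\section{Structures and energy estimates}\label{S3}

\subsection{Proof of Lemma \ref{WT}}
The second equation in \eqref{E} says that $\mathbf w$ is parallel to $v$, so $\mathbf w=\pm\varpi J$. Both $\mathbf w$ and $J$ are divergence free, and hence $\T\varpi=0$. Next, \eqref{E} can be written as
\[
\p_\alpha v^\alpha=-(c_s^{-2}-1)v^\alpha\p_\alpha h,\qquad v^\alpha\p_\alpha v_\beta=-e^{2h}\p_\beta h .
\]
Subtracting $v^\beta\p_\beta$ of the first equation from the divergence of the second gives the equation for $h$. Since $\p_tv^0=b^i\p_tv_i+\Phi\cdot\p h$, these equations also give \eqref{dc}.

Finally, apply $\p_\gamma$ to $G^{\alpha\beta}\p_\alpha v_\beta=0$. Use $\p_\gamma v_\beta-\p_\beta v_\gamma=\Phi\varpi$, $|\varpi|\lesssim|\p v|$ and $|\p_t\varpi|\lesssim|\nabla\varpi|$. This bounds $\Box_gv$, and the chain rule bounds $\Box_gF(v)$.\qed

\subsection{Hyperbolic reduction and stability}
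We use the Godunov variables (cf.\ \cite{RS}) $Z_\beta=e^{-2h}v_\beta$ and $\Pi^\alpha=pZ^\alpha$. Then $\p\Pi^\alpha/\p Z_\beta=\mathcal Q^{\alpha\beta}$, so \eqref{EQ} reads $\Pi^\alpha_{ZZ}\p_\alpha Z=0$. In the rest frame, for a covector $(\nu_0,\nu_1,0)$, the matrix $\nu_\alpha\Pi^\alpha_{ZZ}$ is a positive multiple of
\[
\begin{pmatrix}c_s^{-2}\nu_0&\nu_1&0\\ \nu_1&\nu_0&0\\0&0&\nu_0\end{pmatrix},
\]
which is positive definite if $\nu_0>|\nu_1|$. By Lorentz covariance, $\Pi^0_{ZZ}>0$, and the system is symmetric hyperbolic.

By the classical theory \cite{M,KP}, a smooth solution continues as long as it stays in a compact set $\mathcal K$ of states and $\int B\,dt$ is finite. It satisfies
\begin{equation}\label{en}
\|U(t)\|_{H^k}\lesssim e^{C|\int_0^tB|}\,\|U(0)\|_{H^k},\qquad k\ge0 .
\end{equation}
The next lemma is the relative entropy estimate of Dafermos \cite{Da}.

\begin{lemma}\label{stab}
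Let $s>1$ and $U,U'\in C([0,T];H^s)$. Suppose that $U$ solves \eqref{EQ}, and that $U'$ takes values in $\mathcal K$ and has residual $\mathcal R^\beta=\p_\alpha\mathcal Q^{\alpha\beta}(U')$. There is $\epsilon_{\mathcal K}>0$ such that, as long as $|U-U'|\le\epsilon_{\mathcal K}$,
\[
\|U-U'\|_{L^\infty L^2}\lesssim e^{C\|\p U'\|_{L^1L^\infty}}\big(\|(U-U')(0)\|_{L^2}+\|\mathcal R\|_{L^1L^2}\big).
\]
\end{lemma}
\begin{proof}
The equation gives $\p U\in L^\infty L^2$, so the chain rule applies. Put
\[
\eta^\alpha=(Z-Z')\cdot\Pi^\alpha_Z(Z)-\Pi^\alpha(Z)+\Pi^\alpha(Z').
\]
Then $\eta^0\approx|Z-Z'|^2$, and
\[
\p_\alpha\eta^\alpha=-\p_\alpha Z'\cdot\big(\Pi^\alpha_Z(Z)-\Pi^\alpha_Z(Z')\big)=-\mathcal R\cdot(Z-Z')+O(|\p Z'||Z-Z'|^2).
\]
Integrate in $x$ and apply Gronwall's inequality.
\end{proof}

\subsection{Transport estimates}
Let $\ba(t,x)$ be the Lagrangian label, defined by $\T\ba=0$ and $\ba(0,x)=x$. Then $\varpi=\varpi_0\circ\ba$. The velocity is not in $H^2$, but the labels are. The proof uses a corrected transported quantity, a device also found in \cite{W}.

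\begin{lemma}\label{lab}
Let $U$ be a smooth solution on $[-T,T]$, $T\le1$, with values in $\mathcal K$. If $\|B\|_{L^4}$, $\|U\|_{L^\infty H^1}$ and $\|\nabla\varpi_0\|_{L^2}$ are $O(1)$, then $\ba(t,\cdot)$ is uniformly bi-Lipschitz. Moreover, $f\mapsto f\circ\ba(t,\cdot)$ is uniformly bounded on $H^k$ for each $k\in[0,2)$.
\end{lemma}
\begin{proof}
The first claim follows from $\nabla b\in L^1L^\infty$. It gives the case $k\le1$, and also $\|\nabla\varpi\|_{L^2}\lesssim1$.

Substituting $\p_t=\T-b\cdot\nabla$, write $\Box_g=\gamma^{ij}\p_i\p_j+\T^\alpha V^\beta\p_\alpha\p_\beta$. Here $\gamma$ and $V$ are smooth functions of $v$, and $\gamma$ is positive definite. We have
\[
\T(\gamma^{ij}\p_i\p_j\ba)=-(\gamma^{ij}\p_i\p_jb^l)\p_l\ba+O(|\p v||\nabla^2\ba|).
\]
So by \eqref{wt}, the quantity $W=\gamma^{ij}\p_i\p_j\ba-(V^\beta\p_\beta b^l)\p_l\ba$ satisfies
\[
|\T W|\lesssim|\p v||\nabla^2\ba|+|\p v|^2+|\nabla\varpi| .
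\]
In two dimensions $\|\nabla^2f\|_{L^2}\lesssim\|\gamma^{ij}\p_i\p_jf\|_{L^2}$, because $\int\det\nabla^2f=0$. Gronwall's inequality now gives $\|\nabla^2\ba\|_{L^2}\lesssim1$.

By the fractional Leibniz rule and Sobolev embedding, a bounded function with gradient in $L^2$ is a multiplier on $H^{k-1}$ for $1<k<2$. Apply this to $\nabla(f\circ\ba)=\nabla\ba^{\mathrm T}(\nabla f)\circ\ba$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{S4}

Fix $\delta>0$ with $3\delta<\min\{s-s_*(\sigma),\sigma-1\}$. Consider a smooth solution on $[-T,T]$, $T\le1$, with values in $\mathcal K$, such that
\begin{equation}\label{boot}
\|U\|_{L^\infty H^s}+\|\varpi_0\|_{H^\sigma}\le M,\qquad\|\p U\|_{L^4C^\delta}\le1 .
\end{equation}
Constants may depend on $\mathcal K$ and $M$, but not on $T$.

\begin{proposition}\label{P1}
Assume \eqref{boot} and let $s'>s_*(\sigma)$. Then for every $f$ and $\lambda$,
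\[
\|\p f_\lambda\|_{L^4L^\infty}\lesssim\lambda^{s'-1}\big(\|\p f_\lambda\|_{L^\infty L^2}+\|\Box_gf_\lambda\|_{L^1L^2}\big).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm1} by using Proposition \ref{P1}]
\textbf{Step 1: the linear equation.} Assume \eqref{boot} and take $s'\in(s_*(\sigma),s)$. For smooth $f$ put
\[
E_\lambda=\|\p f_\lambda\|_{L^\infty L^2}+\|\Box_gf_\lambda\|_{L^1L^2},\qquad E^2=\sum_\lambda\lambda^{2r-2}E_\lambda^2 .
\]
Since $g^{00}=-1$, the difference $\Box_gf_\lambda-P_\lambda\Box_gf$ is a sum of terms $[g,P_\lambda]\nabla\p f_\nu$. Their $L^2$ norms are bounded by
\[
B\|\p f_\nu\|_{L^2},\qquad\nu^{-\delta}\|\p g\|_{C^\delta}\|\p f_\nu\|_{L^2},\qquad\nu\|g_{\approx\lambda}\|_{L^2}\|\p f_\nu\|_{L^\infty}
\]
for $\nu\approx\lambda$, $\nu\gg\lambda$ and $\nu\ll\lambda$, respectively. By Proposition \ref{P1} and $r\le s+1$,
\[
\sum_{\nu\ll\lambda}\nu\|\p f_\nu\|_{L^4L^\infty}\lesssim\lambda^{s+1-r}E.
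\]
Also $\sum\lambda^{2s}\|g_{\approx\lambda}\|_{L^2L^2}^2\lesssim1$. The energy estimate therefore gives
\[
E\lesssim\|\p f(t_0)\|_{H^{r-1}}+\|\Box_gf\|_{L^1H^{r-1}}+T^{\frac14}E .
\]
For small $T$ we absorb the last term. Proposition \ref{P1}, with $s'$ close to $s_*(\sigma)$, then gives \eqref{lin}.

\textbf{Step 2: the bootstrap.} Let $U_0$ be smooth, and suppose that $\|\p U\|_{L^4C^\delta}\le1$ on $[-T,T]$. Then $|U(t)-U_0|\lesssim T^{3/4}$, so for small $T$ the solution stays in a fixed $\mathcal K$. By \eqref{en}, the bounds \eqref{boot} hold with $M$ determined by $M_0$ and $\mathcal I_0$.

Lemma \ref{lab} bounds $\varpi$ in $L^\infty H^\sigma\subset L^\infty C^{2\delta}$. By \eqref{wt}, $\|\Box_gh\|_{H^{s-1}}\lesssim B$, so Step 1 with $r=s$ gives $\|\p h\|_{L^4C^{2\delta}}\lesssim1$.

The system \eqref{dc} is elliptic, since $|b|<1$, and its coefficients are bounded in $C^{2\delta}$. The interior Schauder estimate \cite{DN} and the equation \eqref{E} give
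\[
\|\p U\|_{C^{2\delta}}\lesssim\|\p h\|_{C^{2\delta}}+\|\varpi\|_{C^{2\delta}}+\|U\|_{L^\infty}.
\]
Splitting at a frequency $\Lambda$, we get $\|\p U\|_{L^4C^\delta}\lesssim\Lambda^{-\delta}+T^{1/4}\Lambda^2$. This is at most $\frac12$ if $\Lambda$ is large and then $T$ is small. By continuity, smooth solutions exist on a uniform interval and satisfy (1) and (2).

\textbf{Step 3: rough data.} We use frequency envelopes as in \cite{IT}. For large dyadic $\nu$, let $U^\nu$ be the solution with data $P_{\le\nu}U_0$. These data are bounded in $\X^{s,\sigma}$. Put
\[
c_\nu=\sum_\lambda\min\Big(\frac\nu\lambda,\frac\lambda\nu\Big)^{\frac12}\lambda^s\|P_\lambda U_0\|_{L^2}.
\]
By \eqref{en} and Lemma \ref{stab},
\[
\|U^\nu\|_{L^\infty H^{s+1}}\lesssim\nu c_\nu,\qquad\|U^{2\nu}-U^\nu\|_{L^\infty L^2}\lesssim\nu^{-s}c_\nu .
\]
The smallness required in Lemma \ref{stab} persists by interpolation with the $H^s$ bounds. Hence $U^\nu$ converges in $C_tH^s$ to a solution $U$, and
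\[
\|U-U^\nu\|_{L^\infty H^s}^2\lesssim\sum_{\lambda\ge\nu}c_\lambda^2 .
\]
These tails are uniformly small on compact sets of data. For fixed $\nu$, the solution $U^\nu$ depends continuously on $U_0$, by interpolation between $L^2$ and $H^{s+1}$. This proves continuous dependence in $H^s$. Uniqueness follows from Lemma \ref{stab} with $U'=U$.

For the vorticity, let $U^n$ be the approximations above, or the solutions for a convergent sequence of data. For fixed $f\in H^2$, the functions $f\circ\ba^n$ converge in $C_tL^2$, because $b^n$ converges uniformly. By Lemma \ref{lab} they are bounded in $H^k$ for some $k>\sigma$, so they converge in $C_tH^\sigma$. By density and Lemma \ref{lab}, $\varpi^n=\varpi^n_0\circ\ba^n$ converges in $C_tH^\sigma$, and so does $\omega^n$.

Finally, (1) and (2) pass to the limit, since finite energy solutions of the linear equation are unique.
\end{proof}

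\section{Proof of Proposition \ref{P1}}\label{S5}

\subsection{A local Strichartz estimate}
Fix $c_*>0$. Let $r,\lambda>0$, and put $N=r\lambda$ and $\ell=(r/\lambda)^{1/2}$. A surface is \emph{admissible} if, in some orthonormal coordinates $(x,y)$ of $\R^2$, it is a graph $x=\phi(t,y)$ over $[0,t']\times\R$, $t'\le r$, with
\[
|\phi_y|\le2,\qquad\big|\phi_t-\sqrt{1+\phi_y^2}\big|\le c_* .
\]
Taking the supremum over admissible surfaces, define
\[
\|F\|_\Z^2=\sup_\phi\int_0^{t'}\sup_{|I|=\ell}\frac1\ell\int_I|F(t,\phi(t,y),y)|^2\,dy\,dt .
\]
This norm is invariant under spatial translations.

\begin{proposition}\label{P2}
Let $0<\kappa<\frac1{10}$. Let $g$ be a smooth inverse metric on $[0,r]\times\R^2$ with bounded derivatives, with $g^{00}=-1$, and with $g=m$ near $t=0$. Suppose that $N$ is large and
\begin{equation}\label{hyp}
r^{\frac34}\|\p g\|_{L^4L^\infty}+r^{\frac32}\|\Box_gg\|_\Z\le N^{-\kappa},\qquad r\|\p g\|_{L^\infty L^\infty}\le N^{\frac13}.
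\end{equation}
If $P$ is a smooth multiplier adapted to $|\xi|\approx\lambda$, then
\[
\|P\p f\|_{L^4L^\infty}\lesssim\lambda^{\frac34}\big(\|\p f(0)\|_{L^2}+\|\Box_gf\|_{L^1L^2}\big).
\]
\end{proposition}

We record a fact about a spatial mollifier $k_\varepsilon$ at scale $\varepsilon$. Suppose that $|\p g(t,\cdot)|\le B$, and that $g'$ is a matrix with $g'^{00}=-1$ and $|g'-g(t,x)|\lesssim\varepsilon B$. Then at $(t,x)$,
\begin{equation}\label{moll}
\big|g'^{\alpha\beta}\p_\alpha\p_\beta(k_\varepsilon*g)-k_\varepsilon*\Box_gg\big|\lesssim B^2 .
\end{equation}
Indeed, the difference contains no $\p_t^2$, so one derivative can be integrated by parts in the convolution.

\subsection{Local energy near a particle path}
From now on assume \eqref{boot}. Let $f$ have frequency $\approx\lambda\gg1$, with
\[
\|\p f\|_{L^\infty L^2}+\|\Box_gf\|_{L^1L^2}=1 .
\]

\begin{lemma}\label{mor}
If $X(t)$ is an integral curve of $\T$ and $\lambda^{-1/2}\le r\ll1$, then
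\[
\iint_{|x-X(t)|\le r}|\p f|^2\,dx\,dt\lesssim r .
\]
\end{lemma}
\begin{proof}
Let $\zeta$ be a weight with $|\zeta|\lesssim r^{-1}$ and $|\p\zeta|\lesssim r^{-2}+r^{-1}B$. Multiplying $\Box_gf$ by $\zeta f$ and using $\|f\|_{L^2}\lesssim\lambda^{-1}$, we get
\begin{equation}\label{lag}
\Big|\iint\zeta\,g(\p f,\p f)\Big|\lesssim r^{-2}\lambda^{-1}\le1 .
\end{equation}
For $j=1,2$ let $z^j=x^j-X^j(t)$, and let $V_j=g^{\alpha\beta}\p_\alpha z^j\p_\beta$. Since $|\ddot X|\lesssim B$, the coefficients of $V_j$ have derivatives $O(B)$. Take a bounded function $a$ with $a'\ge0$, $a'\in C_c^\infty$ and $a'\ge1$ on $[-2,2]$. The multiplier $a(z^j/r)V_jf$ gives
\[
\iint r^{-1}a'(z^j/r)\Big[(V_jf)^2-\tfrac12g(\p z^j,\p z^j)g(\p f,\p f)\Big]=O(1).
\]
By \eqref{lag}, it follows that $\iint_{|z^j|\le2r}(V_jf)^2\lesssim r$.

Near the curve, $g$ is positive definite on the span of $\p z^1,\p z^2$, and so it is negative definite on the orthogonal complement. Thus
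\[
|\p f|^2\le C\sum_j(V_jf)^2-C'g(\p f,\p f)
\]
there, with constants $C,C'>0$. Integrate this against a cutoff at scale $r$, and use \eqref{lag} again.
\end{proof}

\subsection{Proof of Proposition \ref{P1} by using Proposition \ref{P2}}
We may assume that $\sigma\le\frac32$. Put
\[
\gamma_\sigma=\frac{3-2\sigma}{5+2\sigma},\qquad\text{so that}\qquad s_*(\sigma)-1=\frac{3+\gamma_\sigma}4 .
\]
Fix $0<\epsilon<\frac1{20}$. It suffices to prove that
\begin{equation}\label{goal}
\|\p f\|_{L^4([0,T];L^\infty)}^4\lesssim\lambda^{3+\gamma_\sigma+\epsilon}\log\lambda ,
\end{equation}
since $[-T,0]$ is symmetric. Bernstein's inequality handles bounded $\lambda$, and also $T\le\lambda^{-1+\epsilon}$. We exclude both cases.

\textbf{Step 1: the cubes.} Define
\[
e=\sum_\nu\nu^{2\sigma-2}\big(|\nabla P_\nu\varpi_0|^2+\nu^{-2}|\nabla^2P_\nu\varpi_0|^2\big),\qquad\int e\lesssim1 .
\]
For a space-time cube $Q$ of side $r$, let $m_Q^2$ be the integral of $e$ over the ball of radius $Cr$ about the label of the centre of $Q$. Here $C$ is a large constant. Call $Q$ \emph{good} if
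\begin{equation}\label{good}
r^{\frac{3+2\sigma}4}\lambda^{\frac{3-2\sigma}4}m_Q\le\lambda^{-\epsilon}.
\end{equation}
Let $r_0$ be the largest number $2^{-j}T$, $j\ge0$, not exceeding $\lambda^{-\gamma_\sigma-\epsilon}$. Tile $[0,T]\times\R^2$ by cubes of side $r_0$, and subdivide bad cubes dyadically until all cubes are good.

Since $m_Q\lesssim1$, every cube produced by subdivision has side at least $\lambda^{-1/4}$. So $O(\log\lambda)$ sizes occur, and always $\lambda^{\epsilon}\le N=r\lambda\le\lambda$.

For $Q=[t_Q,t_Q+r]\times S$, let $Q^*$ be the product of $[t_Q-r,t_Q+r]\subset[-T,T]$ with a fixed large dilate of $S$.

\textbf{Step 2: a local metric.} Fix a good cube $Q$. By a bounded linear change of variables preserving $t$, we may assume that $g=m$ at its centre. As $\T$ is uniformly timelike and $U$ is uniformly continuous, we have $|b|\le1-2c_*$ on any fixed dilate of $Q$, for some fixed $c_*>0$. With $B_Q=B+r^{-1/4}$, we have $|g-m|\lesssim rB_Q$ on $Q^*$, and $B_Q$ is bounded in $L^4([t_Q-r,t_Q+r])$.

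Choose cutoffs $\zeta_0,\zeta_1,\zeta_2$ at scale $r$, with values in $[0,1]$, each equal to $1$ on the support of the previous one. We require that $\zeta_0=1$ on $Q$, and that $\zeta_2$ vanishes near $t=t_Q-r$ and away from $S$. With a compactly supported mollifier, set
\[
\varepsilon(t,x)=rN^{-\zeta_1(t,x)},\qquad\hat g=m+\zeta_2\big(k_{\varepsilon(t,x)}*g-m\big).
\]
Thus $\varepsilon=\lambda^{-1}$ on the support of $\zeta_0$, and $\varepsilon=r$ where $\zeta_2\ne1$. In particular $|\hat g-g|\lesssim\varepsilon B_Q$ on the support of $\zeta_2$. We also have
\begin{gather*}
|\p^j\varepsilon|\lesssim\varepsilon(r^{-1}\log N)^j,\\
|\p_\varepsilon k_\varepsilon*g|+\varepsilon|\p_\varepsilon^2k_\varepsilon*g|+\varepsilon|\p_\varepsilon k_\varepsilon*\p g|\lesssim B .
\end{gather*}
Hence $|\p\hat g|\lesssim B_Q\log N$. Since $\p g\in L^\infty L^8$, also $r|\p\hat g|\lesssim N^{1/4}\log N$. By \eqref{moll} and \eqref{wt},
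\[
|\Box_{\hat g}\hat g|\lesssim B_Q^2+r^{-1}B_Q\log^2N+|k_\varepsilon|*(1_{Q^*}|\nabla\varpi|).
\]
The last term is bounded by $O(\log N)$ averages of translates of $1_{Q^*}|\nabla\varpi|$. Therefore
\begin{equation}\label{gh}
r^{\frac34}\|\p\hat g\|_{L^4L^\infty}+r^{\frac32}\|\Box_{\hat g}\hat g\|_\Z\lesssim r^{\frac34}\log^2N+r^{\frac32}\|1_{Q^*}\nabla\varpi\|_\Z\log N .
\end{equation}

\textbf{Step 3: the vorticity on an admissible surface.} Near $Q$, an admissible surface satisfies $\phi_t-b^1+\phi_yb^2\ge c_*$. So each particle crosses it at most once. The map $(t,y)\mapsto\ba(t,\phi,y)$ is therefore injective there, with Jacobian $\approx1$, and it is Lipschitz in $y$. Moreover,
\[
|\nabla\varpi|\lesssim\sum_\nu|\nabla P_\nu\varpi_0|\circ\ba .
\]
We estimate the $\Z$ norm of each term on $Q^*$.
\begin{itemize}
\item For $\nu\le r^{-1}$, Bernstein's inequality gives $r^{1/2}\nu^{2-\sigma}$.
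\item For $r^{-1}<\nu\le\ell^{-1}$, use $\sup|F|^2\lesssim\nu\int|F|^2dy+\nu^{-1}\int|F_y|^2dy$ on an interval of length $\approx r$, and change variables. This gives $\nu^{\frac32-\sigma}m_Q$.
\item For $\nu>\ell^{-1}$, the change of variables alone gives $\ell^{-\frac12}\nu^{1-\sigma}m_Q$.
\end{itemize}
Summing, and using $\sigma>1$ and \eqref{good}, we obtain
\[
r^{\frac32}\|1_{Q^*}\nabla\varpi\|_\Z\lesssim r^\sigma+r^{\frac32}\ell^{\sigma-\frac32}m_Q\log\lambda\lesssim\lambda^{-\epsilon}\log\lambda .
\]
By \eqref{gh}, $\hat g$ satisfies \eqref{hyp} on $[t_Q-r,t_Q+r]$ with $\kappa=\epsilon/2$.

\textbf{Step 4: summation.} Apply Proposition \ref{P2} to $\zeta_0f$, with $P=1$ on an annulus that contains the spectrum of $f$ well inside. On the support of $\zeta_0$ we have $|\hat g-g|\lesssim\lambda^{-1}B$. Put
\[
\mathcal F=|\Box_gf|+\lambda^{-1}B|\nabla\p f|,\qquad\mathcal E_Q=\frac1r\iint_{Q^*}\big(|\p f|^2+r^{-2}|f|^2\big).
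\]
Then $\|\mathcal F\|_{L^1L^2}\lesssim1$ and $\mathcal E_Q\lesssim1$, and we obtain
\[
\|P\p(\zeta_0f)\|_{L^4L^\infty}^4\lesssim\lambda^3\big(\|\mathcal F\|_{L^1L^2(Q^*)}^4+\mathcal E_Q\big).
\]
Since $N\ge\lambda^\epsilon$, we have $|\p f|\le|P\p(\zeta_0f)|+O(1)$ on $Q$. So it remains to sum the right-hand side over the cubes of each fixed size.

For these cubes the sets $Q^*$ have bounded overlap, so the terms with $\mathcal F$ sum to $O(1)$. For $r=r_0$,
\[
\sum_Q\mathcal E_Q\lesssim T/r_0\lesssim\lambda^{\gamma_\sigma+\epsilon}.
\]
For $r<r_0$, every cube has a bad parent. Since $\int e\lesssim1$, the failure of \eqref{good} shows that the labels of these cubes are covered by
\[
n_r\lesssim\lambda^{2\epsilon}r^{\frac{3+2\sigma}2}\lambda^{\frac{3-2\sigma}2}\lesssim\lambda^{\gamma_\sigma}
\]
balls of radius $O(r)$. The sets $Q^*$ thus lie in $n_r$ tubes of radius $O(r)$ around particle paths. Lemma \ref{mor} gives
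\[
\sum_Q\mathcal E_Q\lesssim n_r+r^{-3}\lambda^{-2}\lesssim\lambda^{\gamma_\sigma}.
\]
This proves \eqref{goal}.\qed

\section{Proof of Proposition \ref{P2}}\label{S6}

\subsection{Reductions}
The proposition is scale invariant. We rescale so that $r=T:=N^{-\kappa/2}$, and put
\[
\mu=\lambda^{-\frac12},\qquad B(t)=1+\|\p g(t)\|_{L^\infty}.
\]
Then $T$ is a fixed negative power of $\lambda$, $\ell\le\mu\le T^{1/2}$, and
\begin{equation}\label{norm}
\|B\|_{L^4}+\|\Box_gg\|_\Z\lesssim1,\qquad\mu B\lesssim1 .
\end{equation}
In particular $\int_I B\lesssim|I|^{3/4}$ for every interval $I$, and $|g-m|\lesssim T^{3/4}$.

We may assume that $g$ has spatial frequency at most $c_0\lambda$, with $c_0$ as small as we like. Indeed, mollifying $g$ at this scale preserves \eqref{norm}, by \eqref{moll}. It changes $\Box_gPf$ by $O(B\|\p f\|_{L^2})$ in $L^2$, and $[\Box_g,P]f$ obeys the same bound by \eqref{com}. Thus $|\nabla\p g|\lesssim\lambda B$.

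\subsection{Null frame and viscous null surfaces}
Fix orthonormal coordinates $(x,y)$. For a graph $x=\phi(t,y)$, write $p=\phi_y$ and $\bar f=f(t,\phi,y)$; the pressure does not appear in this section.

For $|p|\le2$, let $H(g,p)$ be the root near $\sqrt{1+p^2}$ for which $n=(-H,1,-p)$ is null. Then $H_{pp}\gtrsim1$. Put
\[
l=(1,H-pH_p,-H_p),\qquad e=(0,p,1).
\]
Differentiating $g(n,n)=0$ in $p$ shows that the vector $gn$ is parallel to $l$. Expanding $g$ in the basis $l,e,\p_x$, we therefore get
\begin{equation}\label{frame}
\Box_gf=\varsigma\,\p^2f(e,e)+\p^2f(l,\underline l).
\end{equation}
The scalar $\varsigma\ne0$ and the vector $\underline l$ are smooth functions of $(g,p)$.

As in \cite{KR,ST}, we subtract from the curvature $\phi_{yy}$ a multiple of $\p g$. Define $\Psi(g,p)$ and $\psi$ by
\[
\Psi\cdot\p g=-\varsigma^{-1}H_g\cdot\underline l^\alpha\p_\alpha g,\qquad\psi=\phi_{yy}-\Psi(\bar g,p)\cdot\overline{\p g}.
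\]
Instead of the eikonal equation, we solve
\begin{equation}\label{visc}
\phi_t=H(\bar g,p)+\mu^2\psi,\qquad\phi(0,y)=a+\theta y,\qquad|\theta|\le\tfrac32 .
\end{equation}
This is the semilinear heat equation
\[
\phi_t=\tilde H(t,\phi,y,\phi_y)+\mu^2\phi_{yy},\qquad\tilde H=H-\mu^2\Psi\cdot\p g ,
\]
and $|\tilde H_x|+|\tilde H_y|+|\tilde H_{px}|+|\tilde H_{py}|\lesssim B$.

Let $L=\p_t-H_p\p_y$, and call its integral curves $y=Y(t)$ \emph{rays}. Differentiating \eqref{visc}, we find
\begin{align*}
Lp&=H_g\cdot\bar g_y+\mu^2\psi_y,\\
L\phi_{yy}&=H_g\cdot\overline{\p^2g}(e,e)+\mu^2\psi_{yy}+O(B^2+\psi^2).
\end{align*}
For any $f$ we have $L\bar f=\overline{lf}+\mu^2\psi\overline{f_x}$. Hence
\[
L(\Psi\cdot\overline{\p g})=-\varsigma^{-1}H_g\cdot\overline{\p^2g}(l,\underline l)+\mu^2(\Psi_p\cdot\overline{\p g})\psi_y+O(B^2+\psi^2).
\]
Subtract the last two identities and use \eqref{frame}. With $\mathsf b=\tilde H_p$, we obtain
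\begin{equation}\label{psi}
\psi_t-\mathsf b\psi_y-\mu^2\psi_{yy}=F,\qquad|F|\lesssim|\overline{\Box_gg}|+B^2+\psi^2,\qquad\psi(0)=0 .
\end{equation}

\begin{lemma}\label{surf}
The solution of \eqref{visc} exists on $[0,T]$ and is admissible, with $|\psi|\lesssim1$ and $|\phi_{yy}|\lesssim B$. For every ray $Y$, with the weight $\mathsf w=\mu^{-1}(1+\mu^{-2}(y-Y)^2)^{-1}$,
\begin{equation}\label{par}
\sup_t\int\mathsf w(\psi^2+\mu^2\psi_y^2)\,dy+\iint\mathsf w(\mu^4\psi_{yy}^2+F^2)\,dy\,dt\lesssim1 .
\end{equation}
\end{lemma}
\begin{proof}
The maximum principle gives $|p-\theta|\lesssim\int B\lesssim T^{3/4}$, so the solution exists on $[0,T]$.

Suppose that $|\psi|\le K$ up to some time, where $K$ is a large constant. For large $N$, the surface is admissible up to that time. Then \eqref{norm} gives $\iint\mathsf wF^2\lesssim1+TK^4\lesssim1$. Moreover,
\[
|\mathsf b_y|\lesssim B+K,\qquad|\mathsf w_t-\mathsf b\mathsf w_y|\lesssim(B+K)\mathsf w,\qquad\mu|\mathsf w_y|+\mu^2|\mathsf w_{yy}|\lesssim\mathsf w .
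\]
Multiply \eqref{psi} by $\mathsf w\psi$, and its $y$-derivative by $\mu^2\mathsf w\psi_y$. Integrate the term $F_y$ by parts. With $I=\int\mathsf w(\psi^2+\mu^2\psi_y^2)$, this gives
\[
\frac{dI}{dt}+\int\mathsf w\mu^4\psi_{yy}^2\lesssim(B+K)I+\int\mathsf wF^2 .
\]
So \eqref{par} holds, with a constant independent of $K$. Every point lies on a ray, and Sobolev's inequality gives $|\psi|\le C$. Taking $K=2C$ closes the argument.
\end{proof}

In particular, the flow along the rays of one surface is uniformly bi-Lipschitz. We next compare two surfaces. Put $\eta=T^{3/4}$.

\begin{lemma}\label{two}
Let $D=\phi_1-\phi_2$, where the $\phi_i$ solve \eqref{visc} with data $(a_i,\theta_i)$. Let $\Theta=\theta_1-\theta_2$. If $\Theta=0$, then $|D|\approx|a_1-a_2|$. Otherwise there is a curve $Z(t)$ such that
\begin{align}
|D-\Theta(y-Z)|&\lesssim\eta|\Theta|(|y-Z|+\mu),\label{D1}\\
|D_y-\Theta|&\lesssim\eta|\Theta|+B(|y-Z|+\mu).\label{D2}
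\end{align}
For every ray $Y$ of $\phi_2$ we also have
\begin{equation}\label{D3}
|\dot Y-\dot Z|\lesssim|\Theta|+B(|Y-Z|+\mu).
\end{equation}
\end{lemma}
\begin{proof}
We have $D_t=\mathsf cD+\mathsf b'D_y+\mu^2D_{yy}$, where
\[
\mathsf b'=\int_0^1\tilde H_p(t,\phi_2,y,p_2+\tau D_y)\,d\tau,\qquad|\mathsf c|+|\mathsf b'_y|\lesssim B .
\]
The case $\Theta=0$ follows from the maximum principle.

Otherwise, let $Z(0)$ be the zero of $D(0,\cdot)$, and let $\dot Z=-\mathsf b'(t,Z)$. In the variable $z=y-Z(t)$ the drift is $O(B|z|)$. The function $D/\Theta-z$ vanishes initially, and it solves the equation with a source $O(B|z|)$. Comparing it with
\[
\pm\big(e^{C\int_0^tB}-1\big)(z^2+\mu^2)^{1/2}
\]
gives \eqref{D1}. Interpolating with $|D_{yy}|\lesssim B$, on an interval of length $|z|+\mu$, gives \eqref{D2}. Finally $|\mathsf b'-H_p(\bar g_2,p_2)|\lesssim|D_y|+\mu^2B$, and \eqref{D3} follows.
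\end{proof}

\subsection{Superpositions of wave packets}
Let $k$ be an even Schwartz function on $\R$, with $\hat k$ compactly supported away from $0$. Let $w\in C_c^\infty(-1,1)$ be even, with $\sum_{n\in\mathbb Z}w(y-n)^2=1$. For a small constant $c_1$, let $\gamma=(a,\theta,y_0)$ range over
\[
a\in c_1\mu^2\mathbb Z,\qquad\theta\in c_1\mu\mathbb Z\cap[-\tfrac32,\tfrac32],\qquad y_0\in\mu\mathbb Z .
\]
Let $\phi_\gamma$ solve \eqref{visc}, and let $Y_\gamma$ be its ray starting at $y_0$. Define
\[
z_\gamma=x-\phi_\gamma,\qquad w_\gamma=w\Big(\frac{y-Y_\gamma}\mu\Big),\qquad f_\gamma=k(\lambda z_\gamma)w_\gamma .
\]
At a fixed time, an \emph{amplitude} is a function $b_\gamma(y)$ supported in $|y-Y_\gamma|\le\mu$. We measure it by
\[
\|b\|_0^2=\mu^{-1}\int|b|^2dy,\qquad\|b\|_1^2=\|b\|_0^2+\|\mu b_y\|_0^2 .
\]

\begin{lemma}\label{sup}
At each time,
\begin{align}
\Big\|\sum b_\gamma k(\lambda z_\gamma)\Big\|_{L^2}&\lesssim\lambda^{-\frac34}B^{\frac12}\Big(\sum\|b_\gamma\|_1^2\Big)^{\frac12},\label{o1}\\
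\Big\|\sum b_\gamma k(\lambda z_\gamma)\Big\|_{L^2}&\lesssim\lambda^{-\frac34}\mu^{-\frac12}\Big(\sum\|b_\gamma\|_0^2\Big)^{\frac12}.\label{o0}
\end{align}
Let $G(x,y)$ have frequency at most $c_0\lambda$. If the terms in \eqref{o1} are multiplied by $G(\phi_\gamma,y)$, the bound is multiplied by $\|G\|_{L^\infty}$. If they are multiplied by $G(x,y)-G(\phi_\gamma,y)$, the bound is multiplied by $\lambda^{-1}\|G_x\|_{L^\infty}$.
\end{lemma}
\begin{proof}
By Lemma \ref{two}, packets with the same $\theta$ have bounded overlap, up to rapidly decaying tails. There are $O(\mu^{-1})$ values of $\theta$, so Cauchy--Schwarz gives \eqref{o0}.

For \eqref{o1}, take the Fourier transform in $x$, and divide the $y$-axis into intervals $I$ of length $\mu B^{-1/2}$. It suffices to show that
\[
\int_{|\xi|\approx\lambda}\int_I\Big|\sum b_\gamma e^{-i\xi\phi_\gamma}\Big|^2dy\,d\xi\lesssim\lambda B\sum\int_I\big(|b_\gamma|^2+|I|^2|b_\gamma'|^2\big).
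\]
On $I$, write $\phi_\gamma=x_\gamma+p_\gamma(y-y_I)+R_\gamma$, where $|R_\gamma|+|I||R_\gamma'|\lesssim\lambda^{-1}$. Expanding $e^{-i\xi R_\gamma}$ in a power series reduces us to $R_\gamma=0$. The fundamental theorem of calculus and Minkowski's inequality then reduce us to constant $b_\gamma$.

In the variables $\xi$ and $\xi(y-y_I)$, the estimate is now the large sieve inequality. It holds provided that each rectangle of size $\lambda^{-1}\times(\lambda|I|)^{-1}$ contains $O(B)$ of the points $(x_\gamma,p_\gamma)$ of packets meeting $I$.

For two packets in one rectangle, Taylor's formula gives $|D(y_I\pm\mu)|\lesssim B\mu^2$. Then \eqref{D1} gives $|\Theta|\lesssim B\mu$. So $O(B)$ values of $\theta$ occur, and each has $O(1)$ values of $a$ and $y_0$. This proves \eqref{o1}.

For the last claims, let $K=\hat k(D_x/\lambda)$. Let $\tilde W=\sum b_\gamma\tilde k(\lambda z_\gamma)$, where the Fourier transform of $\tilde k$ is supported away from $0$ and equals $1$ near the support of $\hat k$. As in \cite{ST}, the two sums equal $K(G\tilde W)$ and $[G,K]\tilde W$. Apply \eqref{o1} to $\tilde W$.
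\end{proof}

\begin{lemma}\label{err}
If $W=\sum c_\gamma f_\gamma$, then $\|\Box_gW\|_{L^1L^2}\lesssim T^{\frac12}\lambda^{\frac14}\|c\|_{\ell^2}$.
\end{lemma}
\begin{proof}
Drop the index $\gamma$, and let $i,j$ range over $t,y$. Then
\[
\Box_gf_\gamma=\lambda^2k''w\,g(\p z,\p z)+\lambda k'\big(2g(\p z,\p w)-wg^{ij}\phi_{ij}\big)+k\,g^{ij}w_{ij}.
\]
Let $\Phi$ denote smooth functions of $(\bar g,p,\mu^2\psi)$. By Lemma \ref{surf}, $\|\Phi w\|_1+\|\Phi\psi w\|_1\lesssim1$. Put
\[
M_\gamma(t)^2=1+\int\mathsf w(\mu^4\psi_{yy}^2+F^2)\,dy,\qquad\text{so that}\qquad\|M_\gamma\|_{L^2_t}\lesssim1 .
\]

In $g(\p z,\p z)$ and $g(\p z,\p w)$, write $g=\bar g+(g-\bar g)$. The parts containing $g-\bar g$ have amplitudes with $\|\cdot\|_1\lesssim\lambda^2$, and they gain $\lambda^{-1}B$ by Lemma \ref{sup}. For the other parts, we use $\p z=n-\mu^2\psi\,(1,0,0)$ and the fact that $\bar gn$ is parallel to $l$:
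\begin{align*}
\bar g(\p z,\p z)&=\mu^2\Phi\psi,\\
\bar g(\p z,\p w)&=w'\Big(\frac{y-Y}\mu\Big)\Big[\Phi\,\frac{H_p(t,Y)-H_p(t,y)}\mu+\mu\,O_1\Big].
\end{align*}
Here $O_1$ is a term $\Phi\psi$ times a bounded function of $t$. Since $H_p$ is $O(B)$-Lipschitz in $y$, these parts contribute amplitudes with $\|\cdot\|_1\lesssim\lambda B$.

In the remaining terms, the bounded factor $g^{ij}(t,x,y)$ comes out of the sum over $\gamma$. Differentiating \eqref{visc} gives
\[
\phi_{ij}=\Phi\psi+\Phi\cdot\overline{\p g}+O\big(\mu^2(|\psi_y|+|\psi_t|)\big).
\]
The first two terms are covered by \eqref{o1}, taking $G=\p g$ for the second. By \eqref{psi} and \eqref{par}, the last term contributes an amplitude with $\|\cdot\|_0\lesssim\lambda\mu M_\gamma$.

Finally, $w_{ij}$ is an amplitude with $\|\cdot\|_1\lesssim\lambda$, plus a term of size $\mu^{-1}|\ddot Y|$. We have
\[
|\ddot Y|\lesssim B+\mu^2|\psi_y(t,Y)|\lesssim B+M_\gamma .
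\]
We apply \eqref{o0} to the amplitudes that are controlled only in $\|\cdot\|_0$. Altogether,
\[
\|\Box_gW(t)\|_{L^2}\lesssim\lambda^{\frac14}\Big(B^{\frac32}\|c\|_{\ell^2}+\Big(\sum|c_\gamma|^2M_\gamma^2\Big)^{\frac12}\Big).
\]
The bracket is $O(\|c\|_{\ell^2})$ in $L^2_t$, and the lemma follows.
\end{proof}

\subsection{Overlap estimates}
\begin{lemma}\label{over}
If $W=\sum c_\gamma f_\gamma$, then $\|\p W\|_{L^4L^\infty}\lesssim\lambda\|c\|_{\ell^2}$.
\end{lemma}
\begin{proof}
Fix two points $(t_i,x_i,y_i)$, $i=1,2$, with $\tau=t_2-t_1>0$, and let $R\ge1$. Consider the surfaces with $|x_i-\phi(t_i,y_i)|\le R\mu^2$ for both $i$. For a large constant $K$, put
\[
\Delta=KR\mu\big(\tau^{-\frac12}+B(t_2)\big).
\]
We claim that no three of these surfaces have slopes $\theta_1<\theta_2<\theta_3$ with both gaps at least $\Delta$.

Suppose that they do. Let $Y$ be the ray of $\phi_2$ with $Y(t_1)=y_1$. For $j=1$ or $3$, apply Lemma \ref{two} to $D=\phi_j-\phi_2$. As $|D(t_i,y_i)|\le2R\mu^2$, \eqref{D1} gives $|y_i-Z(t_i)|\le\mu$. By \eqref{D3}, $|Y-Z|\lesssim\mu+|\Theta|\tau$ on $[t_1,t_2]$. Then \eqref{D2} and $\mu\le|\Theta|\tau^{1/2}$ give
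\[
\int_{t_1}^{t_2}|D_y(t,Y)-\Theta|\,dt\lesssim\eta|\Theta|\tau+\tau^{\frac34}(\mu+|\Theta|\tau)\ll|\Theta|\tau .
\]
Hence $\int_{t_1}^{t_2}D_y(t,Y)^2dt\ge\frac12\Theta^2\tau$. By \eqref{visc} and the convexity of $H$,
\[
\frac d{dt}D(t,Y)\ge C^{-1}D_y^2-CB|D|-C\mu^2 .
\]
Since $\Theta^2\tau\ge K^2R^2\mu^2$, we conclude that $D(t_2,Y(t_2))>2R\mu^2$.

Now consider the time $t_2$. By \eqref{D2} and the choice of $\Delta$, the function $D/\Theta$ is increasing on $|y-Z|\le\mu$. By \eqref{D1}, it has the sign of $y-Z$ elsewhere. As $D(t_2,y_2)\le2R\mu^2$, the number $Y(t_2)-y_2$ must have the sign of $\Theta$. This cannot hold for both $j=1$ and $j=3$, which proves the claim.

The slopes are therefore covered by two intervals of length $2\Delta$. For each slope there are $O(R)$ surfaces, and on each surface $O(1)$ packets have $|y_1-Y_\gamma(t_1)|\le\mu$. Summing over dyadic $R$ and using the decay of $k$, we get
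\[
\sum_\gamma|\p f_\gamma(t_1,x_1,y_1)|\,|\p f_\gamma(t_2,x_2,y_2)|\lesssim\lambda^2\big(|t_1-t_2|^{-\frac12}+B(t_1)+B(t_2)\big).
\]
The kernel in brackets maps $L^{4/3}$ to $L^4$, by the Hardy--Littlewood--Sobolev inequality and $B\in L^4$. The lemma follows by the $TT^*$ argument.
\end{proof}

\subsection{Matching the initial data}
Let $f_0$ have spectrum in $\{|\xi|\approx\lambda,\ |\xi'|\le1.1|\xi|\}$, where $(\xi,\xi')$ is dual to $(x,y)$. Choose $\hat k=1$ on the relevant range of $\xi/\lambda$. Write $\hat f_0(\xi,y)$ for the transform in $x$.

Expand $w((y-y_0)/\mu)\hat f_0(\xi,y)$ in the Fourier series $e^{-i\xi\theta y}$, $\theta\in c_1\mu\mathbb Z$. Then expand its coefficients, as functions of $\xi$, in the series $e^{-i\xi a}$, $a\in c_1\mu^2\mathbb Z$. Both expansions are valid if $c_1$ is small. The terms with $|\theta|>\frac32$ are rapidly decreasing in $\lambda$. By Parseval's identity, up to these terms,
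\[
f_0=\sum c_\gamma f_\gamma(0),\qquad\|c\|_{\ell^2}\lesssim\lambda^{\frac34}\|f_0\|_{L^2}.
\]

Let $f_\gamma^-$ be the packets constructed in the coordinates $(-x,-y)$, labelled so that $f^-_\gamma(0)=f_\gamma(0)$. Since $g=m$ near $t=0$,
\[
\p_tf^-_\gamma(0)=-\p_tf_\gamma(0)=\sqrt{1+\theta^2}\,\p_xf_\gamma(0)+b_\gamma k(\lambda z_\gamma),\qquad\|b_\gamma\|_1\lesssim\mu^{-1}.
\]
Thus $\frac12\sum c_\gamma(f_\gamma+f^-_\gamma)$ has data $(f_0,0)$. By \eqref{o1}, $\frac12\sum c_\gamma(1+\theta^2)^{-1/2}(f^-_\gamma-f_\gamma)$ has data $(0,\p_xf_0)$, up to a relative error $O(\mu)$.

Two sectors cover all directions. So Lemmas \ref{err} and \ref{over} give the following. For any $f$ with data of frequency $\approx\lambda$ and $\|\p f(0)\|_{L^2}\le1$, there is a function $W$ with
\begin{equation}\label{param}
\|\p(W-f)(0)\|_{L^2}+\|\Box_gW\|_{L^1L^2}\lesssim T^{\frac12},\qquad\|\p W\|_{L^4L^\infty}\lesssim\lambda^{\frac34}.
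\end{equation}

\subsection{Conclusion}
Fix $n$ with $T^{n/2}\le\lambda^{-1/4}$; it depends only on $\kappa$. Choose multipliers $P^0=P,P^1,\dots,P^n$ adapted to $|\xi|\approx\lambda$, with $P^{j+1}P^j=P^j$. Let $A_j$ be the best constant in
\[
\|P^j\p f\|_{L^4L^\infty}\le A_j\big(\|\p f(0)\|_{L^2}+\|\Box_gf\|_{L^1L^2}\big).
\]
By Duhamel's principle and the energy estimate, it suffices, up to a constant, to test this on solutions of $\Box_gf=0$ with $\|\p f(0)\|_{L^2}=1$. For these, \eqref{com} gives $\|\Box_gP^jf\|_{L^1L^2}\lesssim T^{3/4}$.

Take $W$ as in \eqref{param} for the data of $P^jf$, and write
\[
P^jf=P^{j+1}W+P^{j+1}(P^jf-W).
\]
This gives $A_j\lesssim\lambda^{3/4}+T^{1/2}A_{j+1}$. Bernstein's inequality gives $A_n\lesssim\lambda$. Hence $A_0\lesssim\lambda^{3/4}$.\qed

\section{Proof of Theorem \ref{thm2}}\label{S7}

We may assume that $\epsilon$ is small. In each case we construct a family of approximate solutions $U'$, bounded in $H^s$ and tending to zero uniformly. We take $U_0=U'(0)$, and suppose that a solution $U$ with norm at most $\epsilon^{-1}$ exists. The $L^2$ bounds obtained below from Lemma \ref{stab}, interpolated with the $H^s$ bounds, make $U-U'$ tend to zero uniformly. So by continuity the lemma applies on the whole time interval.

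\subsection{Case (a)}
Write $(x,y)=(x^1,x^2)$. We choose the parameters in the order $\tau_*,\Lambda,\epsilon_1,f,\delta_1$, and then let $\lambda\to\infty$.

\textbf{Step 1: a steepening profile.} Take $F_0\in C_c^\infty(\R^2_{\vartheta,Y})$ with $\p_\vartheta F_0\ge-1$ and $F_0=-\vartheta$ near the origin. The solution of $F_\tau+FF_\vartheta=0$ with data $F_0$ is smooth for $\tau<1$. Its $L^2$ norm is conserved, while $\|F_\vartheta\|_{L^2}^2\gtrsim(1-\tau)^{-1}$. Since $s>1$, there are $\tau_*<1$ and $\Lambda$ such that
\[
\|SF(\tau_*)\|_{L^2}\ge2\epsilon^{-3},\qquad S=|D_\vartheta|^s1_{|D_\vartheta|\le\Lambda}.
\]
Put $\Gamma=1+\sup_{\tau\le\tau_*}\|F_\vartheta\|_{L^\infty}$.

Given a small $\epsilon_1$, cut off the $\vartheta$-frequencies of $F$ smoothly near $0$ and near $\infty$. We obtain a Schwartz function $f$ such that, on $[0,\tau_*]$,
\[
\|f-F\|_{H^3}+\|f_\tau+ff_\vartheta\|_{L^2}\le\epsilon_1 .
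\]

\textbf{Step 2: a periodic system of lenses.} Set
\[
A_0=\frac1{c\epsilon},\qquad\mu=\Big(\frac{c_2\epsilon}{A_0}\Big)^2\lambda^{3-2s},\qquad N=\frac1{\lambda\mu^2},\qquad\mathsf P=A_0\lambda^{-\frac32}\mu^{\frac12},
\]
where $c_2>0$ is a small constant independent of $\epsilon$. Then $\lambda^s\mathsf P=c_2\epsilon$ and $N\approx\lambda^{4s-7}$.

Assume for now that $s\ge\frac74$. Then $\sigma<\frac32$ and $s<\frac{25}{14}$, so $1\lesssim N\lesssim\lambda^{1/7}$.

Let $\mathcal H=\frac12(\p_\vartheta^{-1}\p_Y^2+Y^2\p_\vartheta)$. At each $\vartheta$-frequency $\xi\ne0$, this is a harmonic oscillator with eigenvalues $i\,\mathrm{sgn}(\xi)(n+\frac12)$. So $e^{-z\mathcal H}$ is unitary and $4\pi$-periodic in $z$. The function $\tilde u=e^{-z\mathcal H}f(\tau)$ is smooth in $(z,\tau)$ with values in the Schwartz space.

Let $\fr(z)\in(0,1]$ be smooth and $4\pi$-periodic, with
\[
\fr=1\ \text{ for }|z|\le\tfrac12\delta_1,\qquad\fr=\delta_1^2\ \text{ for }\delta_1\le|z|\le2\pi .
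\]
Put $\mathsf t=Nct$, and let a dot denote $d/d\mathsf t$. Define $z$ and $\tau$, both vanishing at $t=0$, and a function $\Omega(\mathsf t)$ by
\[
\dot z=\fr^{-2},\qquad\frac{d\tau}{dt}=\epsilon^{-1}\fr^{-\frac12},\qquad\Omega=\fr^{-4}-\ddot\fr/\fr .
\]
The function $\Omega$ is smooth, periodic and independent of $\lambda$. The value $\tau=\tau_*$ is reached at a time $t_*\le\epsilon$. Define
\[
u=\fr^{-\frac12}\,\tilde u\Big(\vartheta+\frac{\dot\fr}{2\fr}Y^2,\frac Y\fr\Big).
\]
For fixed $\tau$, this is the classical lens transform (see \cite{Ca}). It maps solutions of $\tilde u_z+\mathcal H\tilde u=0$ to solutions of
\[
\mathcal Lu:=\dot u+\tfrac12\p_\vartheta^{-1}u_{YY}+\tfrac12\Omega Y^2u_\vartheta=0,
\]
and it is unitary at each $\vartheta$-frequency. Restoring the dependence on $\tau$, put $\mathcal N=N\mathcal Lu+A_0uu_\vartheta$. Then
\[
c\,\|\mathcal N\|_{L^2}\,dt=\|e^{-z\mathcal H}f_\tau+\tilde u\tilde u_\vartheta\|_{L^2}\,d\tau,\qquad cA_0\|u_\vartheta\|_{L^\infty}\,dt=\|\tilde u_\vartheta\|_{L^\infty}\,d\tau .
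\]

The key point is that $d\tau$ is a constant multiple of $\fr^{3/2}dz$. Each period begins with an interval of $\fr^{3/2}dz$-measure $\delta_1/2$ on which $\fr=1$. The part of the period with $\mathrm{dist}(z,4\pi\mathbb Z)\ge\delta_1$ has measure at most $4\pi\delta_1^3$. So outside a fraction $O(\delta_1^2)$ of $[0,\tau_*]$, the operator $e^{-z\mathcal H}$ is within time $\delta_1$ of the identity. For $\delta_1$ small, depending on $f$ but not on $\lambda$, we conclude that
\begin{equation}\label{lens}
\int_0^{t_*}\|\mathcal N\|_{L^2}\,dt\lesssim\epsilon_1,\qquad A_0\int_0^{t_*}\|u_\vartheta\|_{L^\infty}\,dt\lesssim\Gamma,\qquad\|Su(t_*)\|_{L^2}\ge\epsilon^{-3}.
\end{equation}

\textbf{Step 3: the approximate solution.} Let $\vartheta=\lambda(x-ct)$ and $Y=y/\mu$. Let $R=\lambda^{\epsilon_2}$ with $\epsilon_2>0$ small, and let $\chi\in C_c^\infty$ equal $1$ on $[-2,2]$. Define the pulse $\varphi$ and the waveguide $V$ by
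\begin{gather*}
\varphi=\frac{2A_0}{\kappa_2\lambda^2}\,\p_\vartheta^{-1}u,\qquad V=(\p_y\Xi,-\p_x\Xi),\\
\Xi=\frac{N\mu}{3\kappa_1\lambda}\,\chi(x)\,\Omega(Nx)\,Y^3\chi(Y/R).
\end{gather*}
Let $U'$ correspond to the covector
\[
v'=\bar V+\p\varphi,\qquad\bar V=\big(-\sqrt{1+|V|^2},V_1,V_2\big).
\]
Its vorticity is $\mathrm{curl}\,V$. Because $s<s_*(\sigma)$, for small $\epsilon_2$ we have
\begin{equation}\label{guide}
\|V\|_{H^{\sigma+1}}\lesssim R^C\lambda^{-2}\mu^{-\frac52-\sigma}\to0 .
\end{equation}
Also $u=f(0)$ at $t=0$, so $\|\p\varphi(0)\|_{H^s}\lesssim\lambda^s\mathsf P+o(1)$. Hence $\|U'(0)\|_{\X^{s,\sigma}}\le\epsilon$ if $c_2$ is small.

We estimate the residual \eqref{res}. Call a term \emph{negligible} if it is $o(\mathsf P)$ in $L^1L^2$. A term bounded by $o(\lambda^{-1})$ times a fixed rapidly decaying function of $(\vartheta,Y)$ is negligible. With constants depending on the earlier parameters,
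\[
|V|\lesssim R^C\frac N\lambda,\qquad|V_2|\lesssim R^C\frac{N^2\mu}\lambda,\qquad|\nabla V|\lesssim R^C\frac{N}{\lambda\mu},
\]
and
\[
\frac N{\lambda\mu}=N^2\mu=N^{\frac32}\lambda^{-\frac12}\lesssim\lambda^{-\frac27}.
\]

Consider first the last term in \eqref{res}. It is $O(|V\cdot\nabla V|+|\p\varphi||\nabla V|)$, and the second part is negligible. The first part is $O(R^CN^3\lambda^{-2})$ on a set of area $O(R\mu)$. Its norm is therefore $O(R^CN^3\lambda^{-1/2}\mathsf P)$, which is negligible since $N^3\lesssim\lambda^{3/7}$.

Next, $\bar V$ has $h=0$ and $\mathrm{div}\,V=0$, so it solves the continuity equation exactly. Hence
\[
\p_\alpha J^\alpha(v')=G^{\alpha\beta}(v')\p_\alpha\p_\beta\varphi+O(|\p\varphi||\nabla V|).
\]
Let $n=(-c,1,0)$. Up to rapidly decaying factors,
\[
\p\varphi=n\varphi_x+O(\lambda^{-2}\mu^{-1}),\qquad\p^2\varphi=n\otimes n\,\varphi_{xx}+O(\lambda^{-1}\mu^{-1}).
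\]
At the rest state $G(n,n)=0$. The formula for $G$ shows that the derivatives of $G(n,n)$ in the directions $(0,1,0)$ and $n$ are $q\kappa_1$ and $q\kappa_2$, where $q$ is evaluated at $h=0$. Let $\p_t'$ denote the time derivative at fixed $\vartheta$. Taylor expansion of $G$ gives, up to negligible terms,
\[
\p_\alpha J^\alpha(v')=q\Big(\frac2c\,\p_t'\varphi_x+\varphi_{yy}+(\kappa_1V_1+\kappa_2\varphi_x)\varphi_{xx}\Big).
\]
Indeed, each omitted term is $\lambda^{-1}$ times a rapidly decaying factor times
\[
O\Big(R^C\Big(\frac{N^2}\lambda+\frac N{\lambda\mu}+N^2\mu\Big)\Big).
\]

We may also replace $V_1$ by $\frac{N}{\kappa_1\lambda}\Omega(\mathsf t)Y^2$. Replacing $Nx$ by $\mathsf t$ costs a relative error $O(R^CN^2/\lambda)$. Removing the cutoffs costs $O(NR^{-M})$ for every $M$. What remains is exactly $\frac{4qA_0}{\kappa_2\lambda}\mathcal N$. By \eqref{lens},
\begin{equation}\label{fin}
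\|\mathcal R\|_{L^1L^2}\lesssim(\epsilon_1+o(1))\mathsf P,\qquad\|\p U'\|_{L^1L^\infty}\lesssim\Gamma+o(1).
\end{equation}
The constants here depend only on the equation of state.

If $s<\frac74$, then $N\to0$ and no waveguide is needed. Take $V=0$, $\Omega=0$, $\tau=t/\epsilon$ and $u=f(\tau)$. Then $\mathcal N=A_0(f_\tau+ff_\vartheta)+O(N)$, and the omitted terms have relative size $O((\lambda\mu)^{-1})\to0$. So \eqref{lens} and \eqref{fin} hold again.

\textbf{Step 4: inflation.} By Lemma \ref{stab} and \eqref{fin},
\[
\|(U-U')(t_*)\|_{L^2}\lesssim e^{C\Gamma}(\epsilon_1+o(1))\mathsf P .
\]
We have $v_1'=V_1+\frac{2A_0}{\kappa_2\lambda}u$. Restrict to $x$-frequencies at most $\Lambda\lambda$, and use \eqref{lens} and \eqref{guide}. This gives
\[
\|U(t_*)\|_{H^s}\ge c_2\epsilon\big(C^{-1}\epsilon^{-3}-C\Lambda^se^{C\Gamma}\epsilon_1\big)-o(1).
\]
We choose $\epsilon_1$ so that $\Lambda^se^{C\Gamma}\epsilon_1\le1$. For small $\epsilon$ and large $\lambda$, the right-hand side exceeds $\epsilon^{-1}$. This is a contradiction.

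\subsection{Case (b)}
We use the following fact. There are an $H^\infty$ solution $(V,\pi)$ of the incompressible Euler equations on $\R^2$ and a time $t_1$, with $t_1\le\epsilon$ if $\sigma=1$, such that
\begin{equation}\label{inc}
\|\mathrm{curl}\,V(0)\|_{\dot H^\sigma}\le\epsilon^2,\qquad\|\mathrm{curl}\,V(t_1)\|_{\dot H^\sigma}\ge\epsilon^{-2}.
\end{equation}

For $\sigma<1$, C\'ordoba, Mart\'inez-Zoroa and O\.za\'nski \cite[Theorem 1]{CMO} construct finite energy solutions with vorticity data in $C_c^\infty$, whose vorticity has $H^\sigma$ norm at most $1$ initially and arbitrarily large at time $1$. The $L^2$ norm of the vorticity is conserved, so rescaling amplitude and time gives \eqref{inc}.

For $\sigma=1$, Bourgain and Li \cite{BL} construct vorticity data that are arbitrarily small in $\dot H^1\cap\dot H^{-1}\cap L^1\cap L^\infty$, and whose solution is unbounded in $\dot H^1$ on every interval $(0,t_0]$. Mollify these data. The stability of Yudovich solutions and the lower semicontinuity of the norm then give \eqref{inc}.

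Let $\ell\to0$, put $a=\ell^\sigma$, and define
\[
U'=(a^2\pi,aV)\Big(\frac{at}\ell,\frac x\ell\Big),\qquad0\le t\le t_*=\ell^{1-\sigma}t_1 .
\]
For small $\ell$ we have $t_*\le\epsilon$. This scaling preserves the $\dot H^\sigma$ norm of the vorticity. Since $s\le\sigma+1$, the family is bounded in $H^s$, and $\|U'(0)\|_{\X^{s,\sigma}}\le\epsilon$.

The terms of order $a/\ell$ in the continuity equation cancel, and so do the terms of order $a^2/\ell$ in the momentum equation. The residual is thus $O(a^3/\ell)$ times an $L^2$ function of $x/\ell$. Hence
\[
\|\mathcal R\|_{L^1L^2}\lesssim a^2\ell,\qquad\|\p U'\|_{L^1L^\infty}\lesssim1,
\]
with constants depending on $V$. Lemma \ref{stab} gives $\|(U-U')(t_*)\|_{L^2}\lesssim a^2\ell$.

Fix $\Lambda$ so that the frequencies below $\Lambda$ carry half of the second norm in \eqref{inc}. On frequencies below $\Lambda/\ell$, the vorticities of $U$ and $U'$ differ in $\dot H^\sigma$ by $O(\Lambda^{1+\sigma}a)$, which tends to $0$. So $\|\omega(t_*)\|_{H^\sigma}>\epsilon^{-1}$ for small $\ell$. This is a contradiction.\qed

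\end{document}
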